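\documentclass[aps,pre,onecolumn]{revtex4-1}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathrm{E}}
\begin{document}

\title{Critical exponents of explosive percolation for a large number of choices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In the best-of-$m$ model of explosive percolation, each end of a new link is placed in the smallest of $m$ sampled clusters. The critical exponents of this model have so far been known only numerically, and their rapid decay with $m$ only from fits. Here we determine this decay and prove it from the evolution equations, with no scaling hypothesis. For all sufficiently large $m$, the percolation cluster and the critical size distribution obey two-sided power-law bounds in which $\beta$ and $\tau-2$ equal $e^{-m/\ln 2}$ up to a power of $m$. The threshold follows a different law: $1-t_c$ equals $e^{-m}$ up to a power of $m$. We also prove that the mean cluster size diverges exactly at the threshold, and that the scaling relation between $\beta$ and $\tau$ holds whenever either exponent exists. The method rests on an identity linking cluster sizes $s$ and $2s$ and on a maximum principle. A separate, nonrigorous expansion gives the prefactor $1/\ln 2$.
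\end{abstract}
\maketitle

\section{Introduction}

When links are added at random to a large set of vertices, a percolation cluster appears at a threshold $t_c$ in the number $t$ of links per vertex. Its relative size grows as $S\propto(t-t_c)^\beta$, and at $t_c$ the number of clusters of size $s$ falls off as $s^{-\tau}$. For the classical random graph, $\beta=1$ and $\tau=5/2$ \cite{SA}. The same values have been proved for all Achlioptas processes with bounded-size rules, in which the choice among candidate links does not distinguish between large clusters \cite{RWbounded}.

Rules that compare clusters of all sizes behave differently. Simulations first suggested that they produce a jump, called explosive percolation \cite{ADS}. Da Costa, Dorogovtsev, Goltsev, and Mendes introduced the best-of-$m$ model and found a continuous transition with a very small $\beta$ \cite{dC10}. Riordan and Warnke proved continuity for a broad class of rules \cite{RWcont}, but their theorem does not give the exponents.

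What is known about the exponents of this model is numerical. They were computed with high precision for $m=2,3,4$ in Ref.~\cite{dC14a}, and for $m\le20$ from equations for the scaling functions in Ref.~\cite{dC14b}. The law $\beta\sim m^{-1}e^{-m}$ was proposed in Ref.~\cite{dC10}. The later data have been summarized by the fits $\beta\approx e^{-1.43m}$ \cite{dC14b,OSK} and $\log_{10}\beta\approx-0.615m-0.0915$ \cite{HD}. Hoagland and Durrett \cite{HD} derived relations between the exponents assuming a scaling form. They asked how fast $\beta$ vanishes, and conjectured that $\tau\to2$ and that the susceptibility exponents tend to $1$.

In the present work we prove, for large $m$, that
\begin{equation}
\beta,\ \tau-2=m^{O(1)}e^{-m/\ln2},\qquad 1-t_c=m^{O(1)}e^{-m}.
\label{main}
\end{equation}
The precise statement, which does not presuppose that the exponents exist, is given in Sec.~\ref{s4}. The decay rate is thus $1/\ln2=1.4427\ldots$. To our knowledge, this is the first proof that an Achlioptas-like process started from isolated vertices has $\beta<1$.

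\section{The model}

The process starts from $N$ isolated vertices. In each step we draw two independent samples of $m$ uniformly random vertices, keep from each sample a vertex whose cluster is smallest, and link the two kept vertices. Let $P(s,t)$ be the fraction of vertices in clusters of size $s$ after $tN$ steps, in the limit $N\to\infty$. For real $s\ge0$ put $T(s,t)=1-\sum_{u\le s}P(u,t)$. We often omit the argument $t$. The evolution equations are \cite{dC10,dC14a}
\begin{equation}
\partial_tP(s)=s\sum_{u+v=s}Q(u)Q(v)-2sQ(s),\qquad Q(s)=T(s-1)^m-T(s)^m,
\label{master}
\end{equation}
with $P(s,0)=\delta_{s,1}$. They are triangular and so have a unique solution. By Theorem~1 of Ref.~\cite{RWconv}, the fractions of vertices in clusters of size $s$ and in the largest cluster converge in probability to $P(s,t)$ and to $S(t)=\lim_{s\to\infty}T(s,t)$. It therefore suffices to study Eq.~(\ref{master}). We define $t_c=\sup\{t:S(t)=0\}$.

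Let $X$ be a random size with $\Pr(X>s)=T(s)$, so that $X=\infty$ with probability $S$. Let $Y,Y'$ be independent, with $\Pr(Y>s)=\Pr(Y'>s)=T(s)^m$. These are the sizes of the merging clusters. If $\varphi$ vanishes for all large arguments, including $\infty$, Eq.~(\ref{master}) gives
\begin{equation}
\partial_t\E[\varphi(X)/X]=\E[\varphi(Y+Y')-\varphi(Y)-\varphi(Y')].
\label{test}
\end{equation}
In particular,
\begin{equation}
\partial_tT(s)=2\E[Y;\,Y\le s<Y+Y']\ge0 .
\label{flux}
\end{equation}
Integrating Eq.~(\ref{flux}) over sizes gives two more relations. For $B(s,t)=\E(1-s/X)_+=s\int_s^\infty T(w)w^{-2}dw$,
\begin{equation}
\partial_tB(s)=\E[K_s(Y,Y');\,\min(Y,Y')<\infty],\qquad K_s(u,v)=\min(u,s)+\min(v,s)-\min(u+v,s).
\label{B}
\end{equation}
Here $0\le K_s\le\min(u,v)$, $K_s=0$ if $u+v\le s$, and $K_s=s$ if $u,v\ge s$. Taking $s=1$ shows that $\E[1/X]=1-t$ for $t\le t_c$, so $t_c\le1$. For the truncations $\chi_n=\int_0^nT\,ds$ of the mean cluster size $\chi=\E X$,
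\begin{equation}
\partial_t\chi_n\le2\Big(\int_0^nT^m\,ds\Big)^2 .
\label{chi}
\end{equation}

Finally, Eq.~(\ref{master}) is the forward equation of a Markov process $X_t$, the size of the cluster of a tagged vertex. From size $u$ it jumps at rate $2uQ(u)/P(u)$, by an independent increment distributed as $Y$. The forward equations are triangular, so this process has law $P(\cdot,t)$.

Throughout, $m$ is large, and $o(1)$ refers to $m\to\infty$. The positive constants $C,c$ and those implied by $O(\cdot)$ do not depend on $m$, $s$, or $t$. We write
\[
\ell=\frac{\ln m}{m},\qquad\rho=m^{-30},\qquad\varepsilon=m^{-20},\qquad\kappa=\frac1{2\ln2}.
\]

\section{The approach}

We begin with the picture behind the proof. At $m=\infty$ the two smallest clusters always merge, as in Huffman's algorithm \cite{Huffman}. The sizes then occupy one octave. Its lower edge, the front, passes size $s$ when a time $D(s)$ remains, and $\int_s^{2s}D=1/2$. At finite $m$, a cluster overtaken by the front is picked at rate $2ms$, so it survives until $t_c$ with probability about $e^{-2msD(s)}$. These survivors form the critical distribution.

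The difficulty is that at $m=\infty$ the product $sD(s)$ is periodic in $\ln s$ and remembers the initial state forever. For isolated vertices it is a sawtooth with minimum $1/2$, which leads to $e^{-m}$. We must show that at finite $m$ this modulation relaxes, so that $sD(s)$ comes close to $\kappa$. This leads to $e^{-2m\kappa}=e^{-m/\ln2}$.

\subsection{The front}

Put $\theta=1-2/m$, $\lambda=2m\theta$, and
\begin{gather*}
\Gamma(s)=\E[Y;Y\le s]=\int_0^s[T(u)^m-T(s)^m]\,du,\qquad g(s)=\frac{\E[(1-\theta s/X)_+;\,X\le s]}{T(s)},\\
M(s)=\sup_{u\le s}g(u),\qquad\tilde M(s)=\sup_{u\le s}(u/s)^{1/2}g(u).
\end{gather*}
For $s<1$, $g=0$. For $s\ge1$ we set $g=\infty$ at $t=0$, and $M$ is finite and continuous for $t>0$.

The weight $1-\theta s/X$ is at least $1/m$ when $X>s-s/m$. Hence $T(s-s/m)\le[1+mg(s)]T(s)$, and by iteration
\begin{equation}
\ln\frac{T(u)}{T(s)}\le m^2\ln\frac{es}{u}\,\sup_{u\le w\le s}g(w),\qquad u\le s.
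\label{slow}
\end{equation}
Suppose that $M(s)\le m^{-4}$. Inserting Eq.~(\ref{slow}) into $T(u)^m-T(s)^m\le mT(u)^m\ln[T(u)/T(s)]$ and integrating, we get
\begin{equation}
\Gamma(s)\le Cm^3\tilde M(s)\,sT(s)^m .
\label{Gamma}
\end{equation}

Now use Eq.~(\ref{test}) with $\varphi(u)=(u-\theta s)_+\mathbf 1_{u\le s}$. A pair with $Y+Y'\le s$ contributes at most $\min(Y,Y')\mathbf 1_{Y+Y'>\theta s}\le2YY'/(\theta s)$. The remaining pairs contribute at most $-2T(s)^m\E\varphi(Y)$ in total. Since $Q(u)\ge mT(s)^{m-1}P(u)$ for $u\le s$, we have $\E\varphi(Y)\ge m\theta sT(s)^mg(s)$. As $T$ increases with time, it follows that
\begin{equation}
\partial_tg(s)\le sT(s)^{2m-1}\big[Cm^6\tilde M(s)^2-\lambda g(s)\big].
\label{g}
\end{equation}

Suppose that $M(s,t_0)\le\mu\le m^{-6}$. As long as $M\le2\mu$, the right side of Eq.~(\ref{g}) is negative wherever $g\ge\mu$. So $M(s,t)\le\mu$ for all $t\ge t_0$, and for $u\le s$
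\begin{equation}
g(u,t)\le\mu\exp\Big(-\lambda\int_{t_0}^tuT(u)^{2m-1}dt'\Big)+Cm^5\mu^2 .
\label{decay}
\end{equation}
Let $t(s)$ be the first time at which $M(s)\le\rho$. We say that size $s$ is \emph{cleared} from then on. The function $t(s)$ is nondecreasing and vanishes for $s<1$.

\medskip\noindent\textbf{Lemma 1.} \emph{Let $t_0\ge t(s)$ and $A=T(s,t_0)$. Then $T(s,t)\le(1+m^5\rho)A$ for $t\le t_0+mA^{1-2m}/s$.}

\smallskip\noindent\emph{Proof.} Let $H=(2/s)\int_{s/2}^sT(w)\,dw$. By Eq.~(\ref{slow}), $T(s)\le H\le(1+Cm^2\rho)T(s)$. Equations~(\ref{flux}) and (\ref{Gamma}) give
\[
\partial_tH\le\frac4s\,\Gamma(s)\int_0^sT^m\,dw\le Cm^3\rho\,sH^{2m}.
\]
Over the stated interval, $H$ therefore grows by a factor of at most $1+Cm^4\rho$. $\square$

\medskip\noindent\textbf{Lemma 2.} \emph{Let $t_0\ge t(s/2)$, $A=T(s/2,t_0)$, and $T(s,t_0)\ge(1-\alpha)A$ with $0\le\alpha\le1$. Put $\xi=sA^{2m-1}(t-t_0)$ and $y=T(s,t)/A$. Then $s$ is cleared by $\xi=\alpha+C\ell$, and until it is cleared $\int y^{m-1}d\xi\le C\ell$.}

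\smallskip\noindent\emph{Proof.} Keep in Eq.~(\ref{flux}) only the pairs with $s/2<Y\le s$ and $Y'>s/2$. This gives $dy/d\xi\ge1-y^m$ for $y\le1$. Since $\int_0^{1-\rho}y^{m-1}(1-y^m)^{-1}dy\le30\ell$, the value $1-\rho$ is reached by $\xi=\alpha+30\ell$, and up to that moment $\int y^{m-1}d\xi\le30\ell$.

At that moment $T(s/4)\le(1+2m^5\rho)A$, by Lemma~1 and Eq.~(\ref{slow}). Hence $g(u)\le T(s/4)/T(s)-1\le4m^5\rho$ for $s/2<u\le s$. Apply Eq.~(\ref{decay}) with $\mu=4m^5\rho$. After a further interval $C\ell$ of $\xi$, all these $g(u)$ are below $\rho$. During that interval $y^{m-1}\le2$ by Lemma~1. $\square$

\medskip
Apply Lemma~2 with $\alpha=1$ along the sizes $s,2s,4s,\dots$. By Eq.~(\ref{slow}), $T(2s,t(2s))\ge(1-Cm^2\rho)T(s,t(s))$, so the bounds on successive time intervals shrink with ratio at most $1/2+o(1)$. Hence $t_*=\lim_{s\to\infty}t(s)$ is finite. We will see that $t_*=t_c$. Define
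\[
a(s)=T(s,t_*),\qquad\delta_s=a(s)^{1-2m}/s .
\]
Summing the intervals and using Lemma~1 and Eq.~(\ref{slow}), we obtain $t_*-t(s)\le3\delta_s$ and
\begin{gather}
T(s,t)=[1+O(m^5\rho)]\,a(s)\quad\text{for }t(s)\le t\le t_*+4\delta_s,
\label{flat}\\
a(s)\le a(u)\le a(s)(es/u)^{m^2\rho}\quad\text{for }u\le s.
\label{aslow}
\end{gather}

We next show that the system is subcritical before $t_*$. Let $s$ be a power of $2$, take $t_0=t(s/2)$ in Lemma~2, and put $x=\chi_n/(sA)$. Until $t(s)$ we have $\int_0^sT^m\,dw\le[1+o(1)]sA^m$, so Eq.~(\ref{chi}) gives
\[
dx/d\xi\le2[1+o(1)+y^{m-1}x]^2 .
\]
Suppose that $x\le5/2$ at $t_0$. While $x\le5$, the right side is at most $2+o(1)+Cy^{m-1}$. By Lemma~2, $x$ stays below $9/2+o(1)$. Thus the bound $\chi(t(s))\le5sT(s,t(s))$, which is true for $s=1/2$, passes from $s/2$ to $s$. For all real $s\ge1$ it follows that
\begin{equation}
\tfrac12sa(s)\le\chi(t(s))\le10\,sa(s),
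\label{chibound}
\end{equation}
where the lower bound is just $\chi\ge sT(s)$. So $\chi<\infty$ and $S=0$ for $t<t_*$, and $\chi\to\infty$ as $t\uparrow t_*$.

\medskip\noindent\textbf{Lemma 3.} \emph{For $s\ge1$, let $t^-(s)$ be the first time at which $T(s)^m=\rho a(s)^m$. Then}
\[
t(s/100)\le t^-(s)\le t(s)\le t^-(s)+C\ell\delta_s,\qquad\int_0^{t^-(s)}[T(s)/a(s)]^mdt\le C\rho\delta_s .
\]

\noindent\emph{Proof.} For $1\le u\le s/100$, Eqs.~(\ref{aslow}) and (\ref{chibound}) give
\[
T(s,t(u))\le\chi(t(u))/s\le2(u/s)^{1/2}a(s)\le a(s)/5 .
\]
Hence $t(s/100)\le t^-(s)$, while $t^-(s)\le t(s)$ follows from Eq.~(\ref{flat}). The interval $[t(u/2),t(u)]$ has length at most $6(s/u)\delta_s$. Summing over $u=2^{-j}s/100$ shows that times before $t(s/100)$ contribute less than $\rho\delta_s$ to the integral. The remaining interval has length at most $300\delta_s$, and on it the integrand is at most $\rho$.

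After $t^-(s)$ we have $T(s)\ge(1-30\ell)a(s)$. Applying Lemma~2 in turn to the sizes $s/64,s/32,\dots,s$, each time with $\alpha=O(\ell)$, gives $t(s)\le t^-(s)+C\ell\delta_s$. $\square$

\medskip
We can now define the central quantities,
\[
D(s)=a(s)^{m-1}\int_0^{t_*}T(s,t)^m\,dt,\qquad W(s)=\int_1^sD(u)\,du .
\]
The function $D$ is nonincreasing, and $sD(s)\le C$. By Lemma~3 and Eq.~(\ref{flat}), for $s\ge1$,
\begin{equation}
R(s)\equiv\frac{t_*-t(s)}{\delta_s}=sD(s)+O(\ell).
\label{R}
\end{equation}

\subsection{The doubling identity}
\label{s3b}

Fix $s\ge1$ and put $A=a(\rho s)$. In this subsection we measure sizes in units of $s$ and use the time $\xi=sA^{2m-1}t$. Unless stated otherwise, time integrals run over $t(\rho s)\le t\le t_*$. Define
\[
\hat T_w=T(ws)/A,\qquad p_w=\hat T_w^m,\qquad D_s(w)=sD(ws),\qquad\nu(u,v)=\int(1-p_u)p_v\,d\xi .
\]
For $\rho\le w\le4$, Eqs.~(\ref{flat}) and (\ref{aslow}) show that $p_w\le1$, and that $p_w=1-O(\varepsilon)$ after $t(ws)$. For $1/4\le w\le4$, Lemma~3 gives $D_s(w)=\int p_w\,d\xi+O(\varepsilon)$.

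The kernel in Eq.~(\ref{B}) has the exact decomposition
\[
K_2(u,v)=\int_1^2(\mathbf 1_{u>w}+\mathbf 1_{v>w})\,dw-\int_0^1(\mathbf 1_{u\le1-r,\,v>1+r}+\mathbf 1_{v\le1-r,\,u>1+r})\,dr .
\]
We integrate Eq.~(\ref{B}) for $B(2s)/A$ over time. The final value is $1-O(\varepsilon)$ by Eq.~(\ref{aslow}). The initial value is $O(\rho)$ by Eq.~(\ref{chibound}), and is zero if $\rho s<1$. Pairs with $\min(Y,Y')\le\rho$ add at most $2\Gamma(\rho s)T(s)^m$ to $\partial_tB$, which by Eq.~(\ref{Gamma}) contributes $O(\varepsilon)$ in total. The other pairs contribute at the rate
\[
2p_\rho\int_1^2p_w\,dw-2\int_0^{1-\rho}(p_\rho-p_{1-r})\,p_{1+r}\,dr .
\]
We conclude that
\begin{equation}
W(2s)-W(s)=\tfrac12+V(s)+O(\varepsilon),\qquad V(s)=\int_0^{1-\rho}\nu(1-r,1+r)\,dr\ge0 .
\label{double}
\end{equation}
Since $D$ is nonincreasing, $sD(s)\ge1/2-O(\varepsilon)$. Hence
\begin{equation}
R(s)\ge\tfrac12-C\ell\quad\text{for all }s\ge1 .
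\label{half}
\end{equation}

The term $V$ is small, but it is what drives the relaxation. To estimate it, let $s\ge4$. The integrand $\nu(1-r,1+r)$ is nonincreasing in $r$. It is at most $C\ell$, because by Lemma~3 only times between $t^-(vs)$ and $t(us)\le t(vs)$ contribute more than $O(\varepsilon)$ to $\nu(u,v)$. By Eq.~(\ref{R}) there is also a constant $C_1$ such that, for $1/2\le u<v\le2$,
\begin{equation}
D_s(u)-D_s(v)\ge C_1\ell\quad\Longrightarrow\quad t(us)\le t^-(vs)\ \text{ and }\ \nu(u,v)=O(\varepsilon).
\label{separate}
\end{equation}

Finer estimates use
\[
\Delta_s(r)=D_s(1-r)-D_s(1+r),\qquad\psi(x)=\frac{x}{e^x-1}.
\]
On $x\ge0$ the function $\psi$ is convex, with $-1/2\le\psi'<0$ and $\psi(x)\le e^{-x/2}$.

\medskip\noindent\textbf{Lemma 4.} \emph{There are a constant $C_2$ and a function $E_s(r)\ge0$ with $\int_0^{1/4}E_s\,dr\le Cm\varepsilon$ such that the following hold for $u=1-r$, $v=1+r$, $0<r\le1/4$.}

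(a) \emph{If $2m[1+C_2(r+\ell)]\le k\le3m$, then $\nu(u,v)\ge\psi(k\Delta_s(r))/k-E_s(r)$.}

(b) \emph{If $r\le\eta\le1/4$, $D_s(1-\eta)-D_s(u)\ge C_1\ell$, and $k=2m(1-\eta)$, then $\nu(u,v)\le\psi(k\Delta_s(r))/k+E_s(r)$.}

\smallskip\noindent\emph{Proof.} Let $\hat\E=A^{-2m}\E$ for functions of the pair $(Y,Y')$. Then $\partial_\xi\hat T_w=2\hat\E[Y;Y\le w<Y+Y']$. Denote by $j_w$ the part of this flux due to pairs with $\min(Y,Y')\le\rho$. Integrating over $w$ and using Eq.~(\ref{Gamma}) gives $\int_{1/2}^2j_w\,dw\le\varepsilon p_{1/4}$. Therefore the quantity $j=\varepsilon+\int(j_u+j_v)\,d\xi$ satisfies $\int_0^{1/4}j\,dr=O(\varepsilon)$. We take $E_s=Cmj$.

Let $n=A^{-1}\E[1/X;\,u<X\le v]$, so that $un\le\hat T_u-\hat T_v\le vn$. By Eq.~(\ref{test}),
\[
\partial_\xi n=q-2p_\rho(p_u-p_v)+O(j_u+j_v),
\]
where $q\ge0$ is the $\hat\E$-weight of the pairs with $Y,Y'>\rho$ and $u<Y+Y'\le v$. At the final time $\xi_*$ we have $n=O(\varepsilon)$. Hence
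\begin{equation}
n=2I-\int_\xi^{\xi_*}q\,d\xi'+O(j),\qquad I=\int_\xi^{\xi_*}(p_u-p_v)\,d\xi' .
\label{n}
\end{equation}
Put $\Theta=kI$. Using $\psi(x)+(1-e^{-x})\psi'(x)=e^{-x}$, one verifies that
\begin{equation}
-\partial_\xi[(1-p_u)\psi(\Theta)]=[\partial_\xi p_u-kp_u(1-p_u)]\psi(\Theta)+k(1-p_u)\big[p_v-(1+\psi'(\Theta))(p_v-p_ue^{-\Theta})\big].
\label{key}
\end{equation}
We integrate this from $t^-(us)$ to $t_*$. The interval has $\xi$-length $O(1)$, and on it $\hat T_u\ge1-C\ell$. By Lemma~3, the left side gives $\psi(k\Delta_s)+O(m\varepsilon)$, and the term $k(1-p_u)p_v$ gives $k\nu+O(m\varepsilon)$. It remains to control the signs of the other two terms.

(a) We may assume $\Delta_s\le30\ell$, since otherwise $\psi(k\Delta_s)\le\rho$. Then $I=O(\ell)$. The flux across $u$ is at most $2(1-p_u)+j_u$, so
\[
\partial_\xi p_u=mp_u\,\partial_\xi\hat T_u/\hat T_u\le kp_u(1-p_u)+2mj_u .
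\]
Equation~(\ref{n}) gives $\hat T_v\ge\hat T_u-2vI-Cj$, and so $p_v\ge p_ue^{-\Theta}-Cmj$. Both steps hold once $C_2$ is large enough. Equation~(\ref{key}) now yields $\psi(k\Delta_s)\le k\nu+Cm^2j$.

(b) By Eq.~(\ref{separate}), size $1-\eta$ is cleared during the whole interval, so $p_{1-\eta}=1-O(\varepsilon)$. Two sizes above $1-\eta$ have a sum above $v$. Hence $q=O(\varepsilon)$, and the flux across $u$ is at least $2(1-\eta)(1-p_u)-C\varepsilon$. It follows that $\partial_\xi p_u\ge kp_u(1-p_u)-Cm\varepsilon$. By Eq.~(\ref{n}), also $p_v\le p_ue^{-m(\hat T_u-\hat T_v)}\le p_ue^{-\Theta}+Cmj$. Equation~(\ref{key}) yields $\psi(k\Delta_s)\ge k\nu-Cm^2j$. $\square$

\subsection{Relaxation of the modulation}

For smooth $W$, Lemma~4 gives $V\approx\pi^2/(48m^2s^2|W''|)$. Equation~(\ref{double}) then resembles a nonlinear diffusion equation, with the number of doublings as time. We do not know that $W$ is smooth, so we use a maximum principle for pairs of points. This adapts the doubling-of-variables method for parabolic equations \cite{IL,AC}.

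\medskip\noindent\textbf{Proposition.} $G\equiv\limsup_{s\to\infty}|sD(s)-\kappa|\le C\ell$.

\smallskip\noindent\emph{Proof.} We already know that $G\le C$. Put
\[
G_1=G+\ell,\quad r_0=C_3\ell,\quad\eta_0=C_4\ell,\quad\Lambda=C_5\ell,\quad h_1=C_6\sqrt{G_1\ell},\quad k_\pm=2m(1\pm\eta_0).
\]
The constants $C_3,\dots,C_6$ are chosen large in this order, and then $m$ is taken large. In Steps 2 and 3, unnumbered constants do not depend on $C_5$ or $C_6$.

\emph{Step 1: reduction to a boundary maximum.} Define
\[
\Omega(h)=\limsup_{s\to\infty}[W(se^h)-W(s)]-\kappa h .
\]
This function is subadditive, with $|\Omega(h)|\le G|h|$. The upper limit is locally uniform in $h$ because $sD(s)$ is bounded. Equation~(\ref{double}) gives $\Omega(-\ln2)\le C\varepsilon$.

For large $s$ and $r\le1/2$ we have $\Delta_s(r)\ge2\kappa r-3G_1$. By Eq.~(\ref{separate}), only $r\le CG_1$ contributes more than $O(\varepsilon)$ to $V$. Since $\nu\le C\ell$, for large $s$
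\begin{equation}
V(s)\le CG_1\ell,\qquad\text{and so}\qquad\Omega(\ln2)\le CG_1\ell .
\label{Vcrude}
\end{equation}

Let $\phi(h)=\Lambda h(\ln2-h)$ on $[0,\ln2]$, extended periodically. Let $\mu$ be the maximum of $\Omega-\phi$ on $[0,\ln2]$. Steps 2 and 3 show that it is attained within $h_1$ of an endpoint. Granting this, $\mu\le CG_1h_1$.

For large $s$ and $0\le h\le\ln2$ we then have
\[
|W(se^h)-W(s)-\kappa h|\le\mu+\Lambda h+C\varepsilon .
\]
The lower bound here follows by subtracting the upper bound for $W(2s)-W(se^h)$ from Eq.~(\ref{double}). Since $D$ is monotone,
\[
\frac{W(se^h)-W(s)}{e^h-1}\le sD(s)\le\frac{W(s)-W(se^{-h})}{1-e^{-h}} .
\]
Choosing $h=\sqrt{G_1h_1}$ gives $G_1\le C(G_1^{3/4}\ell^{1/4}+\ell)$. Hence $G_1\le C\ell$, as required.

\emph{Step 2: regularity at an interior maximum.} Suppose that the maximum is attained at some $h\in[h_1,\ln2-h_1]$. By subadditivity, $\Omega\le\mu+\phi+C\varepsilon$ on $[-\ln2,\ln2]$. Choose a large $s'$ such that, with $s=s'e^h$,
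\[
W(2s)-W(2s')\ge\kappa h+\phi(h)+\mu-\varepsilon .
\]
Put $d=\kappa h+\phi(h)+\mu+C\varepsilon-W(s)+W(s')$ and $\omega(z)=\kappa z+\phi(h+z)-\phi(h)$. With a suitable $C$ in this definition, $d\ge0$ and
\begin{equation}
W(se^z)-W(s)-W(s'e^{z'})+W(s')\le\omega(z-z')+d
\label{touch}
\end{equation}
whenever $|z|,|z'|\le1/2$ and $-1/2\le z-z'\le h_1$. Equation~(\ref{double}) at $s$ and $s'$ gives
\begin{equation}
V(s)\ge V(s')+d-C\varepsilon .
\label{contra}
\end{equation}

For $|z|\le h_1$ we have $\omega(z)=\kappa'z-\Lambda z^2$, where $\kappa'=\kappa+O(\Lambda)$. For $-1/2\le z\le-h_1$ we have $\omega(z)\le\kappa'z+2\Lambda|z|\le\kappa'z+z^2/10$. Put $z'=0$ in Eq.~(\ref{touch}) and use the monotonicity of $D$. For $r\le h_1$ and $\eta\le1/4$ this gives
\begin{equation}
D_s(1+r)\le\kappa'+\frac dr,\qquad D_s(1-\eta)\ge\kappa'+\frac\eta5-\frac d\eta,\qquad\Delta_s(r)\ge\frac r5-\frac{2d}r .
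\label{slopes}
\end{equation}

By Eqs.~(\ref{Vcrude}) and (\ref{contra}), $d\le CG_1\ell$. So Eq.~(\ref{slopes}) applies at $r=C(\sqrt d+\ell)\le h_1$ and gives $\Delta_s(r)\ge C_1\ell$ there. Hence $V(s)\le C\ell(\sqrt d+\ell)$, and Eq.~(\ref{contra}) improves the bound on $d$ to $d\le C\ell^2$. For large $C_3$, the range $r>r_0$ therefore contributes $O(\varepsilon)$ to $V(s)$. The range $r<50d$ contributes at most $Cd\ell$.

Now let $50d\le r\le r_0$. If $\Delta_s(r)\ge C_1\ell$, then $\nu=O(\varepsilon)$. Otherwise $D_s(1-r)\le\kappa'+d/r+C_1\ell$, and by Eq.~(\ref{slopes}) Lemma~4(b) applies with $\eta=\eta_0+10d/r\le1/4$. The derivative of $\psi(k\Delta)/k$ in $k$ is $O(m^{-2})$, uniformly in $\Delta$. Replacing $k$ by $k_-$ thus costs $Cd/(mr)$, which integrates to $O(d\ell+\varepsilon)$. Altogether,
\[
V(s)\le\frac1{k_-}\int_0^{r_0}\psi(k_-\Delta_s)\,dr+Cd\ell+Cm\varepsilon .
\]
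Since $\Delta_s(r)\ge r/10$ for $r\ge5\sqrt d$, the integral is at most $5\sqrt d+C/m$. Equation~(\ref{contra}) now gives $d\le C/m^2$, so the integral is $O(1/m)$. Using Lemma~4(a) at $s'$ as well, we arrive at
\begin{equation}
V(s)-V(s')\le\frac1{k_+}\int_0^{r_0}\big[\psi(k_-\Delta_s)-\psi(k_+\Delta_{s'})\big]dr+\frac{C\ell}{m^2}.
\label{diff}
\end{equation}

\emph{Step 3: the contradiction.} Let $J_s(r)=\int_0^r\Delta_s=2W(s)-W(s-rs)-W(s+rs)$, and let $r\le r_0$. Add the two instances of Eq.~(\ref{touch}) with $z=\ln(1\pm r)$ and $z'=\ln(1\mp r)$. Then add the two instances with $z=0$ and $z'=\ln(1\pm r)$. The results are
\[
J_s(r)\ge J_{s'}(r)+8\Lambda r^2-2d,\qquad J_{s'}(r)\le r^2+2d .
\]
Put $Z(r)=k_+\Delta_{s'}(r)+2m\Lambda r$. Since $\Lambda\ge\eta_0$, these two inequalities imply
\[
\int_0^r(Z-k_-\Delta_s)\,dr'\le2k_+d\quad\text{for all }r\le r_0 .
\]

We now use the classical majorization argument \cite{HLP}. By convexity,
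\[
\psi(k_-\Delta_s)\le\psi(Z)+|\psi'(k_-\Delta_s)|\,(Z-k_-\Delta_s).
\]
The weight $|\psi'(k_-\Delta_s)|$ is nonincreasing in $r$ and at most $1/2$. The second mean value theorem therefore gives
\[
\int_0^{r_0}\psi(k_-\Delta_s)\,dr\le\int_0^{r_0}\psi(Z)\,dr+k_+d .
\]
Everywhere $\psi(Z)\le\psi(k_+\Delta_{s'})$. For $r\le1/m$ we have $k_+\Delta_{s'}(r)\le k_+mJ_{s'}(2/m)\le C$, so in this range $\psi(Z)\le\psi(k_+\Delta_{s'})-cm\Lambda r$. Equation~(\ref{diff}) becomes
\[
V(s)-V(s')\le d+(C\ell-c\Lambda)/m^2 .
\]
For large $C_5$ this contradicts Eq.~(\ref{contra}). $\square$

\section{Critical exponents and amplitudes}
\label{s4}

\noindent\textbf{Theorem.} \emph{There are absolute constants $C$ and $m_0$ such that the following hold for every $m\ge m_0$, with $b_\pm=m^{\pm C}e^{-m/\ln2}$.}

(i) \emph{For all sufficiently large $s$, $\ s^{-b_+}\le\sum_{u>s}P(u,t_c)\le s^{-b_-}$.}

(ii) \emph{$S(t_c)=0$, and for all sufficiently small $\delta>0$, $\ \delta^{b_+}\le S(t_c+\delta)\le\delta^{b_-}$.}

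(iii) \emph{The mean cluster size is finite for $t<t_c$ and diverges as $t\uparrow t_c$. The threshold satisfies $m^{-C}e^{-m}\le1-t_c\le m^Ce^{-m}$.}

(iv) \emph{If one of the limits $\tau-2=-\lim_{s\to\infty}\ln T(s,t_c)/\ln s$ and $\beta=\lim_{\delta\downarrow0}\ln S(t_c+\delta)/\ln\delta$ exists, then so does the other. In that case $\chi=(t_c-t)^{-\gamma+o(1)}$ as $t\uparrow t_c$, and}
\begin{equation}
\beta=\frac{\tau-2}{1-(2m-1)(\tau-2)},\qquad\gamma=1+2(m-1)\beta .
\label{relations}
\end{equation}

\noindent\emph{Proof.} \emph{Few clusters survive.} For $t(s)\le t\le t_*$ put $\zeta=(t_*-t)/\delta_s\le3$, and define
\[
\Phi(s)=\sup_{t(s)\le t\le t_*}g(s,t)e^{-\lambda\zeta}\le\rho,\qquad\tilde\Phi(s)=\sup_{u\le s}(u/s)^{1/2}\Phi(u).
\]
By Eq.~(\ref{aslow}), $\delta_u\ge(1-\varepsilon)\delta_s$ for $u\le s$. Hence $\tilde M(s)\le2\tilde\Phi(s)e^{\lambda\zeta}$, and also $\tilde M(s)\le\rho$. In Eq.~(\ref{g}) we have $sT^{2m-1}=[1+O(\varepsilon)]/\delta_s$. Therefore
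\[
\partial_t(ge^{-\lambda\zeta})\le C(m^6\rho+m\varepsilon)\tilde\Phi(s)/\delta_s ,
\]
and integration from $t(s)$ gives
\[
\Phi(s)\le\rho e^{-\lambda R(s)}+\tfrac12\tilde\Phi(s).
\]
Clearly $\sup\tilde\Phi\le\sup\Phi$. Since $\Phi$ is bounded, also $\limsup\tilde\Phi\le\limsup\Phi$. Using Eq.~(\ref{half}) for all $s\ge1$, and Eq.~(\ref{R}) with the Proposition for large $s$, we obtain
\begin{equation}
\sup_s\Phi(s)\le m^Ce^{-m},\qquad\limsup_{s\to\infty}\Phi(s)\le m^Ce^{-m/\ln2}.
\label{Phi}
\end{equation}
As $g(s,t_*)\le\Phi(s)$, Eq.~(\ref{slow}) gives $a(s)\ge s^{-b_+}$ for large $s$.

\emph{Enough clusters survive.} Let $s$ be large and $s_1=s(1+C_7\ell)$. For a large constant $C_7$, the Proposition and Eq.~(\ref{separate}) give $t(s)\le t_1\equiv t^-(s_1)$. At time $t_1$ we have $T(s)\ge(1-\varepsilon)a(s)$ and $T(s_1)\le(1-\ell)a(s)$. So the tagged cluster lies in $(s,s_1]$ with probability at least $a(s)/m$. The remaining time is $t_*-t_1\le(\kappa+C\ell)\delta_s$.

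While its size is in $(s,s_1+\ell s]$, the tagged cluster jumps at a rate of at most $2ms(1+C\ell)a(s)^{m-1}$. We realize its jumps by thinning a Poisson stream with this rate and with increments distributed as $Y$. The number of increments larger than $s$ in the stream is Poisson, with mean at most $2m\kappa+C\ln m$. The smaller increments are independent of these. By Eq.~(\ref{Gamma}) their sum has mean at most $Cm^4\rho s$, so it is below $\ell s$ with probability at least $1/2$.

If there is no large increment and the small ones sum to less than $\ell s$, the cluster ends in $(s,2s]$. Hence
\[
a(s)-a(2s)\ge m^{-C}e^{-m/\ln2}a(s)
\]
for all large $s$. Iteration gives $a(s)\le s^{-b_-}$ for large $s$, and in particular $S(t_*)=0$.

\emph{The percolation cluster.} Let $t=t_*+4\delta_s$. By Eq.~(\ref{flat}), $S(t)$ and $B(s,t)$ are both at most $T(s,t)\le2a(s)$. For the opposite bound we count mergers of large clusters, in the spirit of Ref.~\cite{RWcont}. Equation~(\ref{B}) gives $\partial_tB\ge s[T(s)^{2m}-S^{2m}]$. Since $T$ and $S$ increase with time, $2a(s)\ge4s\delta_s[a(s)^{2m}-S(t)^{2m}]$. Thus $S(t)^{2m}\ge a(s)^{2m}/2$, and
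\begin{equation}
\tfrac12a(s)\le S(t_*+4\delta_s)\le2a(s).
\label{S}
\end{equation}

By Eq.~(\ref{aslow}), $1/2\le\delta_{2s}/\delta_s\le2/3$, so $s^{-1}\le\delta_s\le Cs^{-1/2}$ for $s\ge1$. Hence $S>0$ immediately after $t_*$, which means that $t_*=t_c$. This proves (i). Equation~(\ref{S}) and the monotonicity of $S$ then give (ii), after enlarging $C$.

For $t(s)\le t\le t(2s)$, Eqs.~(\ref{chibound}) and (\ref{half}) show that $\chi$ is of order $sa(s)$ and that $t_c-t$ is of order $\delta_s$. Together with Eq.~(\ref{S}) and $\ln\delta_s=-\ln s-(2m-1)\ln a(s)$, this gives (iv).

\emph{The threshold.} The statement about $\chi$ in (iii) follows from Eq.~(\ref{chibound}). By Eqs.~(\ref{slow}) and (\ref{Phi}), $1-a(w)\le m^Ce^{-m}\ln(ew)$ for $w\ge1$. Therefore
\[
1-t_c=\E[1/X]=\int_1^\infty[1-a(w)]\,w^{-2}dw\le m^Ce^{-m}.
\]
For the lower bound, $\partial_tP(1)=-2Q(1)$ with $Q(1)\le\min\{1,mP(1)\}$. So $P(1)\ge1/m$ until $t=(1-1/m)/2$, and afterwards it decays at a rate of at most $2m$. Hence $1-t_c\ge P(1,t_c)\ge P(1,1)\ge e^{-m-1}/m$. $\square$

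\medskip
The theorem leaves the power of $m$ undetermined. The following expansion indicates that this power is zero for the exponents. It assumes a scaling form and \emph{is not a proof}.

Suppose that $sD(s)$ tends to a constant $D_\infty$. Then $\Delta_s(r)\approx2D_\infty r$, and Lemma~4 gives $V\approx\pi^2/(48m^2D_\infty)$. Equation~(\ref{double}) yields
\[
2mD_\infty\approx\frac m{\ln2}+\frac{\pi^2}{12m}.
\]
Suppose also that near the front, in the units of Sec.~\ref{s3b}, $\hat T$ depends only on the product $y$ of the size and the remaining time. We neglect the exponentially rare production of clusters in this region. The mass per unit of $\ln s$, namely $\Pi=-y\hat T'(y)$, then obeys $\Pi'=2m\hat T^{m-1}\Pi$. It equals $\tau-2$ far behind the front and $2D_\infty$ ahead of it. Hence
\[
\tau-2=2D_\infty\exp\Big(-2m\int\hat T^{m-1}dy\Big).
\]
Here $\int\hat T^mdy=D_\infty$. Inside the front, $p=\hat T^m$ obeys $dp/dy\approx-2mp(1-p)$, so
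\[
2m\int(\hat T^{m-1}-\hat T^m)\,dy\approx\frac1m\int_0^1\frac{-\ln p}{1-p}\,dp=\frac{\pi^2}{6m}.
\]
Since $a(s)$ stays exponentially close to $1$ while the modulation relaxes, the amplitude in $P(s,t_c)\simeq f(0)s^{1-\tau}$ should also be close to $\tau-2$. We thus expect
\begin{equation}
\beta\simeq f(0)\simeq\tau-2\simeq\frac1{\ln2}\exp\Big(-\frac m{\ln2}-\frac{\pi^2}{4m}\Big).
\label{formal}
\end{equation}

For $m=2,3,4$ this formula gives $0.0235$, $0.00836$, and $0.00243$. The values of $\tau-2$ in Ref.~\cite{dC14a} are $0.0476$, $0.00991$, and $0.00244$. The very close agreement at $m=4$ is probably in part accidental. The logarithmic slope of Eq.~(\ref{formal}) has magnitude $1/\ln2-\pi^2/(4m^2)$, which lies between $1.41$ and $1.44$ for $9\le m\le20$. This is consistent with the published fits.

\section{Discussions and conclusions}

We have obtained the decay rate of the critical exponents of explosive percolation with the number of choices, Eq.~(\ref{main}), directly from the evolution equations. The two rates in that equation have different origins. The threshold is set by the survivors of the first generations of mergers, whose sizes are still close to powers of $2$. The exponents are set by late generations, for which this discrete structure has been smoothed out. The law $m^{-1}e^{-m}$ of Ref.~\cite{dC10} therefore has the correct exponential rate for $1-t_c$, but not for $\beta$.

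The theorem answers the question of Ref.~\cite{HD} on how fast $\beta$ vanishes. It gives $m\beta\to0$, $\tau\to2$, and $\gamma\to1$, for the upper and lower values of the exponents alike. Relations~(\ref{relations}) are due to Refs.~\cite{dC10,dC14a,dC14b} and were rederived in Ref.~\cite{HD}. Here they are obtained without assuming a scaling function. Part (iii) proves, for this rule and large $m$, the conjecture of Riordan and Warnke that the mean cluster size diverges exactly at the percolation threshold \cite{RWsub}.

Three points remain open. We have not evaluated $m_0$, so the theorem makes no claim about $m=2,3,4$, where the numerical values of Ref.~\cite{dC14a} remain the best available. We have confined the exponents to the interval $[b_-,b_+]$, but have not shown that they exist as limits. Finally, the prefactor in Eq.~(\ref{formal}) is unproved. Establishing it would require improving the error in the Proposition from $O(\ln m/m)$ to $o(1/m)$.

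\end{document}
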